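\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\title{Semiorthogonal decompositions of non-ruled surfaces}
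\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every semiorthogonal decomposition of the derived category of a non-ruled surface, all components but at most one consist of complexes whose cohomology sheaves are locally free outside finitely many rational curves, and have the motive of a finite set of points. It follows that the Grothendieck group of a quasiphantom category on a surface is either zero or the whole first homology group of the surface, and that no further decomposition can split it.
\end{abstract}

\maketitle

\section{Introduction}

Minimal surfaces of general type with $p_g=q=0$ have many semiorthogonal decompositions. B\"ohning, Graf von Bothmer and Sosna \cite{BBS} found an exceptional collection of maximal length on the classical Godeaux surface. Its complement is a quasiphantom: a nonzero admissible subcategory with zero Hochschild homology and finite Grothendieck group. Further examples are due to Alexeev and Orlov \cite{AO}, to Galkin and Shinder \cite{GS}, and to B\"ohning, Graf von Bothmer, Katzarkov and Sosna \cite{BBKS}. Lee and Shabalin \cite{LS} found such collections on four families of fake quadrics and asked whether they exist on every surface of general type with $p_g=q=0$; one more family is treated in \cite{KKL}. These papers construct particular decompositions.

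Much less is known about arbitrary decompositions. Kawatani and Okawa \cite{KO} proved that if $p_g>0$, then one of the two components of any decomposition is supported in the canonical base locus. Lin \cite{Lin} refined this using $\Pic^0$, and Pirozhkov \cite{P2} studied the components supported on curves. The arguments that produce such a component need a holomorphic form, so they do not apply when $p_g=q=0$. Indeed, in this case both components usually have full support. This leaves the following question.

\begin{question}
Let $S$ be a surface of general type with $p_g=q=0$. What does an arbitrary semiorthogonal decomposition of $D^b(S)$ look like? Can a quasiphantom on $S$ be cut into two pieces which share its Grothendieck group?
\end{question}

We show that two components are never of comparable size, and that the answer to the second question is no. All surfaces are smooth, projective and connected over $\C$. A surface is \emph{ruled} if it is birational to $C\times\P^1$. Rational curves may be singular.

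\begin{definition}
An object of $D^b(S)$ is \emph{locally free at} $x\in S$ if the stalks at $x$ of all its cohomology sheaves are free (possibly zero). An admissible subcategory of $D^b(S)$ is \emph{small} if there is one nonempty open subset of $S$ on which all its objects are locally free. Otherwise it is \emph{large}.
\end{definition}

\begin{theorem}\label{main}
Let $S$ be a non-ruled surface. In every semiorthogonal decomposition $D^b(S)=\la\A,\B\ra$ exactly one of the two components is small. For every small subcategory there is a finite union of rational curves outside which all its objects are locally free.
\end{theorem}

Let $N(S)\subset K_0(S)$ be the subgroup of numerically trivial classes. It contains the torsion of $K_0(S)$.

\begin{theorem}\label{motive}
Let $S$ be a non-ruled surface and let $D^b(S)=\la\A_1,\dots,\A_m\ra$.
\begin{enumerate}
\item If $\A_i$ is small, then $K_0(\A_i)\cong\Z^r$ for some $r$, and the noncommutative motive of $\A_i$ is the motive of $r$ points.
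\item At most one component is large. If $\A_i$ is large, then $N(S)\subset K_0(\A_i)$.
\item If $H_1(S,\Z)\neq0$ or $p_g(S)>0$, then exactly one component is large, and every exceptional collection on $S$ generates a small subcategory.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{quasi}
Let $\Q$ be a quasiphantom on any surface $S$, with $K_0(\Q)\ne0$. Then $K_0(\Q)\cong H_1(S,\Z)$. In every semiorthogonal decomposition of $\Q$ one component has Grothendieck group $K_0(\Q)$, and all the others have zero motive.
\end{theorem}

In particular all surfaces whose derived categories contain a copy of $\Q$ as an admissible subcategory have the same first homology group. The description of the small components is most precise when there are no rational curves.

\begin{theorem}\label{fake}
Let $S$ be a surface without rational curves and with $H_1(S,\Z)\neq0$, for example one of the fake quadrics of \cite{LS}. Let $\B$ be either a component other than the large one in a semiorthogonal decomposition of $D^b(S)$, or the subcategory generated by an exceptional collection. Then there are finitely many vector bundles $V_1,\dots,V_n$ on $S$ such that every cohomology sheaf of every object of $\B$ is an iterated extension of the $V_j$. Every morphism in $\B$ induces maps of constant rank on cohomology sheaves.
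\end{theorem}

Thus such a $\B$ contains no nonzero torsion sheaf and only finitely many line bundles, in contrast with the subcategory $\la\O,\O(1,0)\ra$ on the true quadric.

These results do not decide the existence question of \cite{LS}. They also stop short of proving that a quasiphantom is indecomposable, because a small component with zero motive might be a nonzero phantom. The missing statement is the following.

\begin{conjecture}
A small subcategory $\B$ on a non-ruled surface with $K_0(\B)=0$ is zero.
\end{conjecture}

It cannot follow from homological dimension alone, since Liu and Shen \cite{LiuShen} found a phantom in the derived category of an algebra of global dimension two. We also do not prove that a large component exists when $p_g=0$, $H_1(S,\Z)=0$ and $m\geq3$.

Let us explain the idea of the proof. For a decomposition $\la\A,\B\ra$, where $\Hom^*(\B,\A)=0$, and a point $x\in S$ we have a triangle
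\begin{equation}\label{triangle}
B_x\to\O_x\to A_x,\qquad B_x\in\B,\quad A_x\in\A .
\end{equation}
For example, if $p_g=q=0$ and $\B=\la\O\ra$, then $B_x=\O$ and $A_x=I_x[1]$. Only one of these two objects is singular at $x$. We show that the same happens for every decomposition, provided that $x$ lies on no rational curve. The reason is that the cohomology sheaves of $B_x$ and $A_x$ agree away from $x$, while $\Ext^1$ from the former to the latter vanishes. If $B_x$ is the object which is locally free at $x$, then it represents the fibre functor of $\B$ at all nearby points. This makes $\B$ small, and it makes the kernel of the projection onto $\B$ generically constant. An argument in the style of Bloch and Srinivas \cite{BS} then determines the motive.

Several of the tools are known. The triangles \eqref{triangle} are used in \cite{KO} and in Pirozhkov's classification of admissible subcategories of $\P^2$ \cite{P1}. Lin and Zhang \cite{LZ} study them for collections of line bundles. The spectral sequence argument of Lemma \ref{ext} is standard on surfaces, see for example \cite{IOU}. Lemma \ref{isolated} is a version for two sheaves of Mukai's observation that rigid torsion-free sheaves are locally free \cite{Mukai}. For subcategories with proper support, the rationality of the curves which are components of the support was proved in \cite{P2}.

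\section{Cohomology sheaves of semiorthogonal objects}

In this section $S$ is any surface. For $E\in D^b(S)$ we write $\cH(E)=\bigoplus_i\cH^i(E)$. We will use the inclusion $H^1(S,\sHom(F,G))\subset\Ext^1(F,G)$ for coherent sheaves $F$, $G$.

\begin{lemma}\label{ext}
If $\Hom^*(B,A)=0$, then $\Ext^1(\cH(B),\cH(A))=0$.
\end{lemma}
\begin{proof}
The spectral sequence
$$
E_2^{p,q}=\bigoplus_i\Ext^p(\cH^i(B),\cH^{i+q}(A))\Longrightarrow\Hom^{p+q}(B,A)
$$
is concentrated in the columns $p=0,1,2$. No differential enters or leaves the middle column, so this column is zero.
\end{proof}

\begin{lemma}\label{torsion}
Let $F$, $G$ be coherent sheaves with torsion subsheaves $T$, $T'$. If $\Ext^1(F,G)=0$, then $\Ext^1(T,T')=0$.
\end{lemma}
\begin{proof}
By Serre duality $\Ext^2(F/T,T')=\Hom(T',(F/T)\otimes\omega_S)^*=0$. So every $\xi\in\Ext^1(T,T')$ is the restriction of a class $\tilde\xi\in\Ext^1(F,T')$. Since $\Ext^1(F,G)=0$, the class $\tilde\xi$ is a composition $F\to G/T'\to T'[1]$. The first arrow vanishes on $T$, hence $\xi=0$.
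\end{proof}

\begin{lemma}\label{isolated}
Let $F$, $G$ be coherent sheaves which are locally free on a punctured neighbourhood of $x$. If $\Ext^1(F,G)=0$, then at least one of them is locally free at $x$.
\end{lemma}
\begin{proof}
If $P$, $Q$ are nonzero sheaves supported at $x$, then $\Hom(P,Q)\ne0$ and $\chi(P,Q)=0$. Therefore
\begin{equation}\label{finite}
\Ext^1(P,Q)\neq0 .
\end{equation}
Suppose that neither $F_x$ nor $G_x$ is free. There are four cases.

\smallskip\noindent
Case 1. Both stalks are torsion-free. Replacing the stalks at $x$ by their double duals gives inclusions $F\subset\tilde F$ and $G\subset\tilde G$. The sheaves $\tilde F$, $\tilde G$ are locally free at $x$, and the quotients $P=\tilde F/F$, $Q=\tilde G/G$ are nonzero and supported at $x$. Every map $F\to Q$ lifts to $\tilde G$, because $\Ext^1(F,G)=0$. The lift extends to $\tilde F$, because $\Ext^1(P,\tilde G)=0$. So $\Hom(\tilde F,Q)\to\Hom(F,Q)$ is surjective. Since $\Ext^1(\tilde F,Q)=0$, its cokernel is $\Ext^1(P,Q)$. This contradicts \eqref{finite}.

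\smallskip\noindent
Case 2. Only $G_x$ has torsion. Let $Q\subset G$ be the subsheaf of sections supported at $x$. Serre duality gives $\Ext^2(F,Q)=0$, so $\Ext^1(F,G/Q)=0$. By Case 1 the sheaf $G/Q$ is locally free at $x$. Hence $Q$ is a direct summand of $G$, and $\Ext^1(F,Q)=0$. But $F_x$ has a minimal free resolution $0\to\O_{S,x}^a\to\O_{S,x}^b\to F_x\to0$ with $a>0$, and the cokernel of $Q^b\to Q^a$ is nonzero by Nakayama's lemma.

\smallskip\noindent
Case 3. Only $F_x$ has torsion. Let $P\subset F$ be the subsheaf of sections supported at $x$. We have $\Hom(P,G)=0$, so $\Ext^1(F/P,G)=0$. By Case 1 the sheaf $F/P$ is locally free at $x$. Hence $P$ is a direct summand of $F$, and $\Ext^1(P,G)=0$. But this group contains $\Hom(P,\tilde G/G)\neq0$.

\smallskip\noindent
Case 4. Both stalks have torsion. The subsheaves $P\subset F$ and $Q\subset G$ of sections supported at $x$ are direct summands of the torsion subsheaves. So Lemma \ref{torsion} contradicts \eqref{finite}.
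\end{proof}

The next lemma is where rational curves appear.

\begin{lemma}\label{rational}
Let $T$ be a torsion sheaf with $H^1(S,\sEnd(T))=0$. Then every irreducible curve $C$ in the support of $T$ is rational.
\end{lemma}
\begin{proof}
Let $\nu:\tilde C\to C\subset S$ be the normalization. The quotient $V$ of $\nu^*T$ by its torsion is a vector bundle of positive rank on $\tilde C$. Pull-back of endomorphisms followed by the trace gives a map
$$
\sEnd(T)\to\nu_*\sEnd(V)\to\nu_*\O_{\tilde C}.
$$
It sends the identity to a nonzero constant, so its cokernel has finite support. Its kernel has support of dimension at most one. Hence the map is surjective on $H^1$, and $H^1(\tilde C,\O_{\tilde C})=0$.
\end{proof}

\section{Projections of points}

Fix a decomposition $D^b(S)=\la\A,\B\ra$ and a point $x\in S$. With the notation of \eqref{triangle}, put $F=\cH(B_x)$ and $G=\cH(A_x)$. The map $\cH^0(B_x)\to\O_x$ is either surjective or zero. Accordingly, the long exact cohomology sequence gives one of the exact sequences
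\begin{equation}\label{two}
0\to G\to F\to\O_x\to0,\qquad 0\to\O_x\to G\to F\to0 .
\end{equation}
In both cases we have a map $G\to F$ which is an isomorphism away from $x$ and is not an isomorphism at $x$.

\begin{lemma}\label{rigid}
We have $H^1(S,\sEnd(F))=0$. Every irreducible curve in the support of the torsion of $F$ is rational.
\end{lemma}
\begin{proof}
Let $T\subset F$ and $T'\subset G$ be the torsion subsheaves. By Lemmas \ref{ext} and \ref{torsion}, the sheaves $\sHom(F,G)$ and $\sHom(T,T')$ have no first cohomology. The maps
$$
\sHom(F,G)\to\sEnd(F),\qquad\sHom(T,T')\to\sEnd(T)
$$
are isomorphisms away from $x$, so they are surjective on $H^1$. It remains to apply Lemma \ref{rational}.
\end{proof}

\begin{lemma}\label{one}
The objects $A_x$ and $B_x$ are not both locally free at $x$. If $x$ lies on no rational curve, then one of them is locally free at $x$.
\end{lemma}
\begin{proof}
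A map of vector bundles which is an isomorphism in codimension one is an isomorphism. Applied to $G\to F$, this proves the first claim. If $x$ lies on no rational curve, then by Lemma \ref{rigid} the sheaf $F$ has no torsion along any curve through $x$. So $F$, and with it $G$, is locally free on a punctured neighbourhood of $x$. The second claim now follows from Lemmas \ref{ext} and \ref{isolated}.
\end{proof}

Now we pass from one object at one point to the whole category on an open set. We write $E^\vee=R\sHom(E,\O_S)$.

\begin{lemma}\label{spread}
Suppose that $I=B_x$ is locally free at $x$. Then there are an open neighbourhood $U$ of $x$ and a morphism $e:I|_U\to\O_U$ such that composition with $e$ gives an isomorphism
\begin{equation}\label{trivial}
\tau_B:\RHom(B,I)\otimes\O_U\xrightarrow{\ \sim\ }B^\vee|_U
\end{equation}
for every $B\in\B$. In particular all objects of $\B$ are locally free on $U$. For $y\in U$, the induced morphism $e_y:I\to\O_y$ lifts to an isomorphism $I\cong B_y$.
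\end{lemma}
\begin{proof}
On a small affine neighbourhood $U_0$ of $x$ the object $I$ is a direct sum of shifts of free sheaves. Hence the morphism $I\to\O_x$ of \eqref{triangle} lifts to $e:I|_{U_0}\to\O_{U_0}$. For $B\in\B$ define $\tau_B$ as the composition
$$
\RHom(B,I)\otimes\O_{U_0}\to R\sHom(B,I)|_{U_0}\xrightarrow{\ e\ }B^\vee|_{U_0}.
$$
This is a morphism of exact functors of $B$. Its derived fibre at $y$ is the map $\RHom(B,I)\to\RHom(B,\O_y)$ induced by $e_y$. For $y=x$ this map is an isomorphism, because $\Hom^*(B,A_x)=0$.

The category $D^b(S)$ is generated by one object as a thick subcategory \cite{BV}. The projection $B_0$ of this object generates $\B$. Let $U\subset U_0$ be the complement of the support of the cone of $\tau_{B_0}$. Then $x\in U$, and the objects $B$ for which $\tau_B|_U$ is an isomorphism form a thick subcategory containing $B_0$. This proves \eqref{trivial}. It follows that $B^\vee|_U$, and hence $B|_U$, is a direct sum of shifts of free sheaves.

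Finally, for $y\in U$ the morphism $e_y$ lifts to $I\to B_y$. The lift induces an isomorphism on $\Hom^*(B,-)$ for all $B\in\B$, so it is an isomorphism.
\end{proof}

Let $U_\B$ be the set of points at which all objects of $\B$ are locally free, and define $U_\A$ in the same way. The three lemmas combine into a statement about every surface.

\begin{theorem}\label{pointwise}
The sets $U_\A$ and $U_\B$ are open and disjoint. Their union contains every point of $S$ which lies on no rational curve.
\end{theorem}
\begin{proof}
By Lemma \ref{spread}, the set $U_\B$ is open and consists of the points $x$ at which $B_x$ is locally free. Duality preserves local freeness at a point and gives a decomposition $\la\B^\vee,\A^\vee\ra$. Since $\O_x^\vee=\O_x[-2]$, the component of $\O_x$ in $\A^\vee$ is $A_x^\vee[2]$. So $U_\A$ is open as well, and consists of the points $x$ at which $A_x$ is locally free. Now apply Lemma \ref{one}.
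\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A non-ruled surface contains at most countably many rational curves, and they do not cover it. So $U_\A\cup U_\B$ is nonempty. Since $S$ is irreducible, exactly one of the two sets is nonempty. Its complement is a closed set covered by countably many rational curves. Every curve in this closed set is therefore rational, and every isolated point of it lies on a rational curve. This applies to any small subcategory $\B$, by taking $\A=\B^\perp$.
\end{proof}

\section{Motives of small components}

We let a kernel $P\in D^b(X\times Y)$ act by $E\mapsto Rp_{2*}(p_1^*E\otimes P)$, and write $\circ$ for convolution of kernels and of their classes in $K_0$. We need the following result of Kuznetsov.

\begin{proposition}[{\cite[Theorem 7.1 and its proof]{Ku}}]\label{kernel}
For a decomposition $D^b(S)=\la\A,\B\ra$ there is a distinguished triangle $P_\B\to\O_\Delta\to P_\A$ in $D^b(S\times S)$ which induces the decomposition triangle of every object of $D^b(S)$.
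\end{proposition}

The restriction of this triangle to $\{x\}\times S$ is \eqref{triangle}. The kernel $P_\A\circ P_\B$ restricts to zero on every $\{x\}\times S$, so it is zero. Hence $P_\B\circ P_\B\cong P_\B$.

\begin{lemma}\label{constant}
In the situation of Lemma \ref{spread} we have $P_\B|_{U\times S}\cong\O_U\boxtimes I$.
\end{lemma}
\begin{proof}
By adjunction $e$ gives a morphism $\O_U\boxtimes I\to\O_\Delta|_{U\times S}$, whose restriction to $\{y\}\times S$ is $e_y$. The perfect complex $Rp_{1*}R\sHom(\O_S\boxtimes I,P_\A)$ has derived fibres $\RHom(I,A_y)=0$, so it is zero. Hence our morphism lifts to $P_\B|_{U\times S}$. By Lemma \ref{spread} the lift is an isomorphism on every $\{y\}\times S$, and so it is an isomorphism.
\end{proof}

For smooth projective $X$ and $Y$, call a class in $K_0(X\times Y)$ \emph{decomposable} if it lies in the image of $K_0(X)\otimes K_0(Y)$. A convolution is decomposable as soon as one of its factors is. We recall that on a surface a class of rank zero with trivial determinant is a linear combination of classes of points.

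\begin{lemma}\label{decomposable}
If $S$ is non-ruled and $\B$ is small, then $[P_\B]$ is decomposable.
\end{lemma}
\begin{proof}
Let $Z\subset S$ be a reduced curve and let $\nu:C\to S$ be its normalization, which may be disconnected. Every subvariety of $Z\times S$ is the birational image of a subvariety of $C\times S$. By induction on dimension, $K_0(C\times S)$ surjects onto the Grothendieck group of coherent sheaves on $Z\times S$. So the localization sequence shows that a class in $K_0(S\times S)$ which vanishes on $(S\setminus Z)\times S$ has the form $(\nu\times1)_*\gamma$ with $\gamma\in K_0(C\times S)$.

\smallskip\noindent
Case 1. $q(S)>0$. Let $x\in U_\B$ and $F=\cH(B_x)$. If $F$ had positive rank, then the trace on $F^{**}$ would split $\O_S$ off $\sEnd(F)$, contrary to Lemma \ref{rigid}. So $F$ has rank zero and is locally free at $x$, that is, it vanishes near $x$. Then $\Hom(B_x,B_x)=\Hom(B_x,\O_x)=0$ and $B_x=0$. Thus $P_\B$ vanishes on $U_\B\times S$. By Theorem \ref{main} we can write $[P_\B]=(\nu\times1)_*\gamma$, where $C$ is a disjoint union of copies of $\P^1$. Every class on $\P^1\times S$ is decomposable.

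\smallskip\noindent
Case 2. $q(S)=0$. By Lemma \ref{constant}, for a suitable curve $Z$ we have
$$
[P_\B]=[\O_S\boxtimes I]+f,\qquad f=(\nu\times1)_*\gamma .
$$
As a correspondence $f$ is $\nu^*$ followed by $\gamma$. So $f\circ f$ is $\nu^*$, followed by the class $\delta=(1\times\nu)^*\gamma\in K_0(C\times C)$, followed by $\gamma$.

Let $C_k$, $C_l$ be components of $C$. Since $q(S)=0$, we have $\Pic(C_k\times S)=\Pic(C_k)\oplus\Pic(S)$. Hence on $C_k\times C_l$ the line bundle $\det\delta$ is an external product. If $\rho$ is the rank of $\delta$ there, then $\delta-(\rho-1)[\O]-[\det\delta]$ is a combination of classes of points, and these are external products too. So $\delta$ is decomposable, and then so is $f\circ f$. Finally $[P_\B]=[P_\B]\circ[P_\B]$ differs from $f\circ f$ by decomposable classes.
\end{proof}

\begin{lemma}\label{numerical}
There is an exact sequence
$$
0\to CH_0(S)_0\to N(S)\xrightarrow{\ \det\ }\Pic^\tau(S)\to0,
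$$
where $CH_0(S)_0$ is the group of zero-cycles of degree zero and $\Pic^\tau(S)$ is the group of numerically trivial line bundles. The group $CH_0(S)_0$ is divisible. If $H_1(S,\Z)\neq0$ or $p_g(S)>0$, then $N(S)\neq0$.
\end{lemma}
\begin{proof}
By Riemann--Roch, a class is numerically trivial if and only if it has rank zero, numerically trivial determinant and Euler characteristic zero. The class $[L]-[\O_S]$ is such a class for every $L\in\Pic^\tau(S)$. The map $CH_0(S)\to K_0(S)$ is injective, since $-c_2$ inverts it on its image. This gives the sequence. The group $CH_0(S)_0$ is generated by images of Jacobians of curves, so it is divisible. If $H_1(S,\Z)\neq0$, then $\Pic^\tau(S)\neq0$. If $p_g(S)>0$, then $CH_0(S)_0\neq0$ by Mumford's theorem \cite{Mumford}.
\end{proof}

We use noncommutative motives with integral coefficients \cite{Tabuada}, see also \cite{GO}. Morphisms from the motive of $D^b(X)$ to the motive of $D^b(Y)$ are the classes in $K_0(X\times Y)$, and the motive of $\B$ is the image of the idempotent $[P_\B]$.

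\begin{proof}[Proof of Theorem \ref{motive}]
(1) Let $\B=\A_i$ be small. Lemma \ref{decomposable}, applied to $\la\B^\perp,\B\ra$, gives $[P_\B]=\sum_{j=1}^nu_j\boxtimes v_j$. Thus the identity of the motive of $\B$ factors through the motive of $n$ points. So the motive of $\B$ is the image of an idempotent $n\times n$ matrix over $\Z$. Such a matrix is conjugate to a diagonal one, and the motive of $\B$ is that of $r$ points for some $r$. In particular $K_0(\B)\cong\Z^r$.

Note also that the projection of $K_0(S)$ onto $K_0(\B)$ is $w\mapsto\sum_j\chi(w\cdot u_j)\,v_j$, which kills $N(S)$. Therefore
\begin{equation}\label{disjoint}
K_0(\B)\cap N(S)=0\quad\text{for every small }\B .
\end{equation}

(2) If $\A_i$ and $\A_j$ were large with $i<j$, then $\la\A_1,\dots,\A_i\ra$ and $\la\A_{i+1},\dots,\A_m\ra$ would both be large, contrary to Theorem \ref{main}. The projection functors have adjoints, so they preserve numerical triviality. Hence
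\begin{equation}\label{sum}
N(S)=\bigoplus_i\bigl(K_0(\A_i)\cap N(S)\bigr).
\end{equation}
By \eqref{disjoint}, only a large component can contribute to this sum.

(3) Here $N(S)\neq0$ by Lemma \ref{numerical}, so some component is large. The Euler form on the Grothendieck group of a subcategory generated by an exceptional collection is nondegenerate. This group therefore meets $N(S)$ in zero, and by (2) the subcategory is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
The finite group $K_0(\Q)$ lies in $N(S)$. It is a direct summand by \eqref{sum}, which holds on every surface. If $S$ were ruled, then $\Pic^\tau(S)=\Pic^0(S)$, so $N(S)$ would be divisible and would have no nonzero finite summand. Hence $S$ is non-ruled.

By Theorem \ref{motive}, the category $\Q$ is large and $K_0(\Q)=N(S)$. Since this group is finite, Lemma \ref{numerical} gives $CH_0(S)_0=0$ and $K_0(\Q)\cong\Pic^\tau(S)$. Then $q(S)=0$, the group $H_1(S,\Z)$ is finite, and $\Pic^\tau(S)\cong\Hom(H_1(S,\Z),\C^\times)$ is isomorphic to it.

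A semiorthogonal decomposition of $\Q$, together with $\Q^\perp$, is a decomposition of $D^b(S)$. Since $N(S)=K_0(\Q)\neq0$, its large component lies in $\Q$ and has Grothendieck group $K_0(\Q)$. The other components of $\Q$ are small with $r=0$, so their motives are zero.
\end{proof}

\section{Case of surfaces without rational curves}

If $S$ contains no rational curve, then it is non-ruled, and $U_\B=S$ for every small $\B$. In this case the local description \eqref{trivial} can be made global.

\begin{lemma}\label{bundles}
Let $\B$ be an admissible subcategory with $U_\B=S$. Then there are vector bundles $V_1,\dots,V_n$ such that every cohomology sheaf of every object of $\B$ is an iterated extension of the $V_j$. Morphisms in $\B$ induce maps of constant rank on cohomology sheaves.
\end{lemma}
\begin{proof}
By Lemma \ref{spread} the isomorphism class of $B_x$ is locally constant in $x$. So all the $B_x$ are isomorphic to one object $I$, and $S$ is covered by open sets $U$ on which \eqref{trivial} holds for this $I$. Let $\Lambda=\Hom^*(I,I)$. It is a finite-dimensional graded algebra, and $W=\cH(I^\vee)$ is a sheaf of graded right $\Lambda$-modules. For $B\in\B$, composition gives a map
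\begin{equation}\label{tensor}
W\otimes_\Lambda\Hom^*(B,I)\to\cH(B^\vee),
\end{equation}
which is natural in $B$. By \eqref{trivial} for $B=I$, the sheaf $W|_U$ is a free $\O_U\otimes\Lambda$-module with generator $e$. Under this identification \eqref{tensor} becomes $\cH(\tau_B)$. So \eqref{tensor} is an isomorphism, and $M\mapsto W\otimes_\Lambda M$ is an exact functor from finite-dimensional graded $\Lambda$-modules to graded vector bundles.

An exact functor to vector bundles takes every morphism to a map with locally free cokernel, that is, to a map of constant rank. A composition series of $\Hom^*(B,I)$ gives a filtration of $\cH(B^\vee)$ with quotients $W\otimes_\Lambda M$, where $M$ is a simple graded module. Up to shift there are finitely many such $M$. We take for the $V_j$ the duals of the nonzero graded pieces of the bundles $W\otimes_\Lambda M$. Both claims follow, because $\cH^i(B)$ is the dual bundle of $\cH^{-i}(B^\vee)$.
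\end{proof}

\begin{lemma}\label{examples}
The fake quadrics of \cite{LS} contain no rational curves and have nonzero first homology.
\end{lemma}
\begin{proof}
These surfaces are free quotients $S=(C_1\times C_2)/\Gamma$ of products of curves of genus at least two. A morphism $\P^1\to S$ lifts to $C_1\times C_2$, so it is constant. The group $\pi_1(S)$ surjects onto the orbifold fundamental group of $C_2/\Gamma$. In the four families of \cite{LS} this orbifold is $\P^1$ with branching orders $(2,2,2,2,2,2)$ or $(2,2,4,4)$, and in both cases its fundamental group surjects onto $\Z/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fake}]
By Theorem \ref{motive} the subcategory $\B$ is small, and by Theorem \ref{main} we have $U_\B=S$. The assertions follow from Lemma \ref{bundles}. By Lemma \ref{examples} the surfaces of \cite{LS} satisfy the hypotheses.
\end{proof}

\section{Appendix: Examples}

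The following examples show that the hypotheses on rulings, rational curves and dimension cannot be dropped.

\smallskip\noindent
\emph{Ruled surfaces.} Let $C$ be a curve of positive genus. In the decomposition
$$
D^b(C\times\P^1)=\la D^b(C)\boxtimes\O(-1),\ D^b(C)\boxtimes\O\ra
$$
each component contains a line bundle on every fibre of the ruling. Both components are large, and both contain nonzero numerically trivial classes.

\smallskip\noindent
\emph{Rational curves.} Let $R$ be a smooth rational curve on an Enriques surface. Then $\O(-R)$ is acyclic, so $\O,\O(R)$ is an exceptional pair. The subcategory which it generates is small by Theorem \ref{motive}, and it contains $\O_R(R)$. So rational curves must be excluded in Theorem \ref{main} even for a minimal surface and a component with full support.

\smallskip\noindent
\emph{Threefolds.} Let $S$ be as in Lemma \ref{examples} and let $E$ be an elliptic curve. The threefold $S\times E$ has no rational curves. Put $\B=\O_S\boxtimes D^b(E)$ and $\A=\B^\perp$. For every point $(x,t)$ the sheaves $\O_S\boxtimes\O_t\in\B$ and $I_x\boxtimes\O_t\in\A$ are not locally free at $(x,t)$. For a nontrivial $L\in\Pic^0(E)$, the classes $[\O_S]\boxtimes([L]-[\O_E])$ and $[I_x]\boxtimes([L]-[\O_E])$ are nonzero and numerically trivial, and they lie in $K_0(\B)$ and $K_0(\A)$ respectively. So Theorems \ref{main} and \ref{motive} fail in dimension three.

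\end{document}
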